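\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmAlph}{Theorem}
\renewcommand{\thethmAlph}{\Alph{thmAlph}}
\newtheorem{corAlph}[thmAlph]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newc\relax
\newcommand{\cR}{\mathcal R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
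\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Isom}{Isom}

\title[Measure equivalence superrigidity of random groups]{Measure equivalence superrigidity and graphical discreteness of random triangular groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a random group in the triangular model, at any density between $1/3$ and $1/2$, is asymptotically almost surely superrigid for measure equivalence: every countable group measure equivalent to it is virtually isomorphic to it. To our knowledge these are the first infinite hyperbolic groups with this property. It follows that every locally compact group containing such a group $\G$ as a lattice has the form $K\rtimes\G$ with $K$ compact, so $\G$ is graphically discrete and action rigid. Both results come from a classification of the measurable cocycles from $\G$ to itself, with no integrability assumption.
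\end{abstract}

\maketitle

\section{Introduction}

Which locally compact groups contain a given finitely generated group as a lattice? Margolis, Shepherd, Stark and Woodhouse \cite{MSSW} call a group \emph{graphically discrete} if every connected locally finite graph on which it acts geometrically has a compact-by-discrete automorphism group. They derive a range of rigidity theorems from this property, and they conjecture that generic hyperbolic groups have it.

Several of their examples are graphically discrete for a stronger reason. Two countable groups are \emph{measure equivalent} if they have commuting measure-preserving actions on a standard measure space, each with a fundamental domain of finite positive measure. For instance, any two lattices in a locally compact group are measure equivalent. A group is \emph{superrigid for measure equivalence} if every countable group measure equivalent to it is virtually isomorphic to it. Non-exceptional mapping class groups \cite{Kid10}, $\Out(F_n)$ for $n\geq3$ \cite{GH21} and many Higman groups \cite{HH25} are superrigid. The proofs recover a combinatorial structure from subgroups that commute with or normalize one another. A hyperbolic group has no such configurations to exploit.

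In this paper we prove that generic hyperbolic groups are nevertheless superrigid, in \.Zuk's triangular model. At density $d$, this model produces a group $\G$ with $n$ generators and $\lfloor(2n-1)^{3d}\rfloor$ relators, chosen independently and uniformly among the cyclically reduced words of length three. A property holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $n\to\infty$. The group $\G$ is a.a.s.\ free if $d<1/3$ and finite if $d>1/2$. In between, it is a.a.s.\ a non-elementary torsion-free hyperbolic group with property~(T) \cite{Zuk03,KK13,ALS15}. Our results cover this whole interval.

\begin{thmAlph}[Theorem \ref{thm:ME}]\label{thm:A}
Let $1/3<d<1/2$. A random triangular group $\G$ at density $d$ is a.a.s.\ superrigid for measure equivalence. More precisely, every countable group measure equivalent to $\G$ admits a homomorphism to $\G$ with finite kernel and finite-index image.
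\end{thmAlph}

\subsection{Rigidity theorems}
We also determine all lattice envelopes of these groups, uniform or not. Recall that a group is \emph{action rigid} if it is virtually isomorphic to every group with which it shares a geometric action on a proper metric space.

\begin{thmAlph}[Theorem \ref{thm:envelopes}]\label{thm:B}
Let $1/3<d<1/2$. A.a.s., every locally compact group $G$ containing $\G$ as a lattice has a compact open normal subgroup $K$ with $G=K\rtimes\G$. In particular, $\G$ is graphically discrete and action rigid.
\end{thmAlph}

Theorems \ref{thm:A} and \ref{thm:B} follow from a statement about cocycles. No integrability, ergodicity or freeness is assumed.

\begin{thmAlph}[Theorem \ref{thm:cocycle}]\label{thm:C}
Let $1/3<d<1/2$. A.a.s., the following holds for every probability-measure-preserving action of $\G$ on a standard space $\Omega$ and every measurable cocycle $f\colon\Omega\times\G\to\G$. There is an invariant partition $\Omega=\Omega_0\sqcup\Omega_1$ such that $f$ is cohomologous to the trivial homomorphism on $\Omega_0$ and to the identity homomorphism on $\Omega_1$.
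\end{thmAlph}

Finite actions already give an algebraic consequence.

\begin{corAlph}[Corollary \ref{cor:virtual}]
Let $1/3<d<1/2$. A.a.s., every homomorphism from a finite-index subgroup of $\G$ to $\G$ is trivial or is the restriction of an inner automorphism. In particular, $\G$ is its own abstract commensurator.
\end{corAlph}

\subsection{Earlier work}
Measure equivalence rigidity began with Furman's theorem on higher-rank lattices \cite{Fur99}; see \cite{Fur11} for a survey, including the consequences for orbit equivalence. For hyperbolic groups there are strong invariants, such as the proportionality class of the $\ell^2$-Betti numbers \cite{Gab02} and the non-vanishing of bounded cohomology \cite{MS06}. The closest rigidity theorem we know is that of Bader--Furman--Sauer \cite{BFS13} for real hyperbolic lattices. It assumes that the cocycles are integrable, and it recovers the ambient Lie group rather than the lattice.

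On the side of lattice envelopes, Bader--Furman--Sauer \cite{BFS20} reduce the problem for hyperbolic groups to totally disconnected envelopes, and settle it for certain negatively curved manifolds. Graphical discreteness is known for hyperbolic groups with low-dimensional sphere or carpet boundaries \cite{MSSW}; the recently announced proof of the Hilbert--Smith conjecture \cite{OAI26} extends that argument to all spheres. Hu \cite{Hu26} treats a family of Coxeter groups. For random groups, Kapovich \cite{Kap26} recently proved isomorphism rigidity in the few-relator model.

\subsection{Methods of proof}
A cocycle is a stationary random map from the Cayley complex of $\G$ to itself. The proof of Theorem \ref{thm:C} has three steps.
\begin{enumerate}
\item We replace the cocycle by a cohomologous one that sends most edges to paths of length bounded independently of $n$ (Section \ref{sec:short}). To do so, we repeatedly move the image of each vertex to a center of the images of its neighbors. This is in the spirit of the fixed point theorems of Gromov \cite{Gro03} and Izeki--Nayatani \cite{IN05}. We track a probability in place of an energy, which is why integrability is not needed.
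\item We study all bounded maps from the link of a vertex to $\G$ (Section \ref{sec:link}). There are $e^{O(n\log n)}$ of them, and there are about $n^{3d}\gg n\log n$ relators. So no such map can be adapted to the relators. We deduce that, for most triangles at the vertex, the image of the opposite side passes through a bounded set, or through its translate by one of the letters of that triangle.
\item These two alternatives give correlations in two unitary representations built from the cocycle. A spectral estimate of \.Zuk's type (Section \ref{sec:spectral}) then produces an invariant vector in one of them, and this identifies the cocycle (Section \ref{sec:rigidity}).
\end{enumerate}
The closure operation in the second step is borrowed from the theory of sparse random structures \cite{SS88,Hru93}, and the count of cells by multiplicities is Ollivier's \cite{Oll04}. Deducing that cocycles are cohomologous from an invariant vector is a standard device; see \cite{Pop07}. The passage from self-couplings to superrigidity is due to Furman \cite{Fur99}, and we use it in the form given in \cite{BFS13}.

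\subsection{Open questions}
The conjecture in \cite[Section 1.5]{MSSW} is stated for the few-relator model and Gromov's density model. Theorem \ref{thm:B} proves a stronger form of its analogue for the triangular model. It does not settle the conjecture for those two models.

\begin{question}
Are random groups in Gromov's model superrigid for measure equivalence at every density $0<d<1/2$?
\end{question}

By Theorem \ref{thm:B} and \cite[Section 11.1]{MSSW}, a positive answer to the next question would imply quasi-isometric rigidity.

\begin{question}
Do random triangular groups at density $1/3<d<1/2$ have the uniform quasi-isometry property?
\end{question}

\section{Preliminaries}

\subsection{Random triangular groups}
Fix $d\in(1/3,1/2)$ throughout. All constants may depend on $d$, and none depends on $n$. Let $S$ be the set of $n$ generators, let $\cA=S\sqcup S^{-1}$ be the set of \emph{letters}, and put $N=2n$. Let $R=(r_i)$ be the list of relators, distinguished by their indices, and let $\G=\langle S\mid R\rangle$. We write $X$ for the Cayley complex, $\dist$ for the word metric, and
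\[
|p|=\dist(1,p),\qquad (p|q)=\tfrac12\bigl(|p|+|q|-\dist(p,q)\bigr).
\]

\begin{thm}[\cite{Zuk03}; see also \cite{Oll04,Oll05,ALS15}]\label{thm:hyp}
There are constants $C_0,\delta\geq1$ such that a.a.s.\ $\G$ is a non-elementary torsion-free hyperbolic group, every edge loop of length $L$ in $X$ bounds a diagram with at most $C_0L$ cells, and
\begin{equation}\label{eq:hyp}
(p|q)\geq\min\{(p|y),(y|q)\}-\delta\qquad\text{for all }p,q,y\in\G.
\end{equation}
\end{thm}

The constants do not depend on $n$ because the isoperimetric constant depends only on $d$, and $\delta$ depends only on that constant and the length of the relators. In a non-elementary torsion-free hyperbolic group, every nontrivial conjugacy class is infinite. We will use this in the following form.
\begin{equation}\label{eq:icc}
\text{A summable conjugation-invariant function on $\G$ is supported on $\{1\}$.}
\end{equation}

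\subsection{The link}
Each relator and its inverse have three cyclic permutations. Write each of these six words as $abc^{-1}$, and let $R^*$ be the resulting list of $6|R|$ triples $(a,b,c)\in\cA^3$. We call its members \emph{triangles}. For a triangle we have $ab=c$ in $\G$. It describes a cell with vertices $1,a,c$, whose side opposite to $1$ is labeled $b$. The list $R^*$ is invariant under
\begin{equation}\label{eq:sym}
(a,b,c)\mapsto(c,b^{-1},a)\qquad\text{and}\qquad(a,b,c)\mapsto(a^{-1},c,b).
\end{equation}
Hence, for a uniformly random triangle, the letters $a,b,c$ and their inverses all have the same law $\mu$. Let $P(a,c)$ be the conditional law of $c$ given $a$. This is the random walk on the link of a vertex, and it is reversible with respect to $\mu$. Let $\rho$ be the norm of $P$ on the functions of mean zero in $L^2(\mu)$.

\begin{lem}\label{lem:link}
There are $\kappa>0$ and an even integer $j\geq2$ such that a.a.s.\ $\mu(a)\geq1/(2N)$ for all $a$, $\rho\leq n^{-\kappa}$, and
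\begin{equation}\label{eq:mix}
\tfrac12\mu(c)\leq P^i(a,c)\leq2\mu(c)\qquad\text{for all $a,c\in\cA$ and $i\geq j$.}
\end{equation}
\end{lem}

\begin{proof}
Let $L(a,c)$ be the number of triangles of the form $(a,\cdot,c)$. Put $D=6|R|/N$, which has order $n^{3d-1}$, and let $J$ be the matrix of ones. The matrix $L$ is a sum of $|R|$ independent symmetric matrices with nonnegative entries summing to $6$. Each has expectation $6N^{-2}(J+E)$ with $\|E\|=O(1)$, and the expectation of its square has norm $O(1/N)$. By the matrix Bernstein inequality \cite{Tro12}, a.a.s.
\[
\|L-(D/N)J\|=O\bigl(\sqrt{D\log N}+D/N\bigr).
\]
By Chernoff's bound, a.a.s.\ every row sum of $L$ is $(1+o(1))D$. This gives the bound on $\mu$, and shows that $\rho=O(\sqrt{\log N/D}+1/N)$. Finally, $|P^i(a,c)/\mu(c)-1|\leq2N\rho^i$, so any even $j>1/\kappa$ will do.
\end{proof}

From now on we assume the conclusions of Theorem \ref{thm:hyp} and Lemma \ref{lem:link}, and we take $n$ large.

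\subsection{Cocycles}
Let $\G$ act on the right of a standard probability space $(\Omega,\P)$, preserving the measure. We ignore null sets. A \emph{cocycle} is a measurable map $f\colon\Omega\times\G\to\G$ with
\[
f(\omega,xy)=f(\omega,x)f(\omega x,y).
\]
It is \emph{cohomologous} to each cocycle $\varphi(\omega)^{-1}f(\omega,x)\varphi(\omega x)$ with $\varphi\colon\Omega\to\G$ measurable. Let $\chi_0(x)=1$ and $\chi_1(x)=x$, regarded as cocycles that do not depend on $\omega$.

For $e\in\{0,1\}$, a cocycle $f$ defines a unitary representation $\pi_e$ of $\G$ on $L^2(\Omega;\ell^2\G)$ by
\[
(\pi_e(x)F)(\omega)(\gamma)=F(\omega x)\bigl(f(\omega,x)^{-1}\gamma\,\chi_e(x)\bigr).
\]
If $F(\omega)$ is the indicator function of a set $Y(\omega)$, then $(\pi_e(x)F)(\omega)$ is the indicator function of $f(\omega,x)Y(\omega x)\chi_e(x)^{-1}$.

\begin{lem}\label{lem:invariant}
If $\pi_e$ has a nonzero invariant vector, then $f$ is cohomologous to $\chi_e$ on an invariant set of positive measure.
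\end{lem}

\begin{proof}
Let $F$ be such a vector. Restrict to the invariant set where $F(\omega)\neq0$, and let $W(\omega)$ be the nonempty finite set on which $|F(\omega)|$ is maximal. Then
\[
W(\omega)=f(\omega,x)W(\omega x)\chi_e(x)^{-1}.
\]
Restricting further, we may assume that $W(\omega)$ has constant cardinality. It suffices to find $\varphi\colon\Omega\to\G$ that satisfies the same equation as $W$.

Suppose $e=0$. As $\G$ is torsion-free, it acts freely by left translation on its nonempty finite subsets. So we can select a point from each such subset equivariantly, and we let $\varphi(\omega)$ be the point selected from $W(\omega)$.

Suppose $e=1$. Then $W(\omega)^{-1}W(\omega)=xW(\omega x)^{-1}W(\omega x)x^{-1}$. The function $\gamma\mapsto\P(\gamma\in W^{-1}W)$ is therefore summable and conjugation-invariant. By \eqref{eq:icc}, $W(\omega)$ is a single point $\varphi(\omega)$.
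\end{proof}

\subsection{Self-couplings}
A \emph{self-coupling} of $\G$ is a standard measure space $\Sigma$ with commuting measure-preserving left and right actions of $\G$, each having a fundamental domain of finite positive measure. It is \emph{taut} if there is a measurable map $\Psi\colon\Sigma\to\G$ with $\Psi(\gamma\sigma x)=\gamma\Psi(\sigma)x$ for all $\gamma,x\in\G$ and almost every $\sigma$. By \eqref{eq:icc}, such a map is essentially unique.

\begin{thm}[{\cite[Theorem 2.1]{BFS13}}]\label{thm:BFS}
Let $\G$ be a countable group whose nontrivial conjugacy classes are infinite and whose self-couplings are all taut. Let $H$ be a countable group measure equivalent to $\G$, or a second countable locally compact group containing $\G$ as a lattice. Then there is a continuous homomorphism $H\to\G$ with compact kernel and finite-index image.
\end{thm}

\section{Averaging over triangles}\label{sec:spectral}

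The next lemma compares a vertex with the opposite side of a random triangle. The first half of its proof is \.Zuk's criterion \cite{Zuk03}.

\begin{lem}\label{lem:spectral}
Let $\pi$ be a unitary representation of $\G$ on $\cH$, and let $\Pi$ be the projection onto the invariant vectors. Let $g\colon\cA\to\cH$ and $\bar g=\E\,g(b)$. Then
\[
\bigl\|\E\,\pi(a)g(b)-\Pi\bar g\bigr\|\leq3\rho\,\bigl(\E\|g(b)\|^2\bigr)^{1/2},
\]
where the expectations are over a random triangle $(a,b,c)$.
\end{lem}

\begin{proof}
The bound $\rho$ for $P$ also holds for $\cH$-valued functions. The operator $\pi(\mu)=\E\,\pi(a)$ is self-adjoint. Given $v\in\cH$, apply the bound to the function $a\mapsto\pi(a)v$. Since $\langle\pi(a)v,\pi(c)v\rangle=\langle v,\pi(b)v\rangle$, we get
\[
\bigl|\langle v,\pi(\mu)v\rangle-\|\pi(\mu)v\|^2\bigr|\leq\rho\bigl(\|v\|^2-\|\pi(\mu)v\|^2\bigr).
\]
So every $t$ in the spectrum of $\pi(\mu)$ satisfies $|t(1-t)|\leq\rho(1-t^2)$, which means that $t=1$ or $|t|\leq2\rho$. The support of $\mu$ generates $\G$, so the fixed vectors of $\pi(\mu)$ are invariant. Thus $\|\pi(\mu)-\Pi\|\leq2\rho$.

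By \eqref{eq:sym}, the law of $b$ given $a$ is $P(a^{-1},\cdot)$. Hence
\[
\bigl\|\E\,\pi(a)g(b)-\pi(\mu)\bar g\bigr\|^2\leq\E\,\bigl\|\E[g(b)\mid a]-\bar g\bigr\|^2\leq\rho^2\,\E\|g(b)\|^2.
\]
The lemma follows by combining the two estimates.
\end{proof}

\section{Shortening cocycles}\label{sec:short}

Put $p_0=1/(100j)$. We call a cocycle \emph{$M$-short} if the set of pairs $(\omega,a)$ with $|f(\omega,a)|>M$ has $(\P\times\mu)$-measure at most $p_0$. When we restrict to an invariant subset of $\Omega$, we renormalize $\P$. In this section we prove the following.

\begin{prop}\label{prop:short}
There is an integer $M_0$ such that, a.a.s., every cocycle is cohomologous to an $M_0$-short cocycle on some invariant set of positive measure.
\end{prop}

\subsection{Centers}
For a finitely supported probability measure $\nu$ on $\G$, define
\[
U_\nu(q)=\int\dist(q,y)\,d\nu(y),\qquad \Phi_\nu(p)=\sup_{q\in\G}\bigl(\dist(p,q)-2U_\nu(q)\bigr).
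\]
The function $\Phi_\nu$ is finite and tends to infinity with $|p|$. A \emph{center} of $\nu$ is a point at which $\Phi_\nu$ is minimal. The set of centers is equivariant under left translation. It does not change if we replace $U_\nu$ by
\[
V_\nu(q)=U_\nu(q)-U_\nu(1)=|q|-2\int(q|y)\,d\nu(y).
\]

\begin{lem}\label{lem:centers}
Let $\eps>0$ and $\ell\geq\delta/\eps$. Suppose that $\nu$ and $\nu'$ both give mass at least $7/8$ to the ball $B(1,\ell)$, and that $|V_\nu-V_{\nu'}|\leq\eps\ell$ on $B(1,7\ell)$. Then every center of $\nu$ is within $13\eps\ell$ of every center of $\nu'$.
\end{lem}

\begin{proof}
We use $V$ in place of $U$ in the definition of $\Phi$. For either measure,
\[
V(q)\geq\tfrac78(|q|-2\ell)-\tfrac18|q|,\qquad\text{so}\qquad \dist(p,q)-2V(q)\leq|p|+\tfrac12(7\ell-|q|).
\]
The choice $q=1$ gives the value $|p|$, so the supremum may be taken over $B(1,7\ell)$. Therefore $|\Phi_\nu-\Phi_{\nu'}|\leq2\eps\ell$ everywhere. If $p$ and $p'$ are centers of $\nu$ and $\nu'$, it follows that $\Phi_\nu(p')\leq\Phi_\nu(p)+4\eps\ell$.

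Let $m$ be a vertex nearest the midpoint of a geodesic from $p$ to $p'$. By hyperbolicity, for every $q$,
\[
\dist(m,q)\leq\max\{\dist(p,q),\dist(p',q)\}-\tfrac12\dist(p,p')+2\delta+\tfrac12.
\]
Thus $\Phi_\nu(p)\leq\Phi_\nu(m)\leq\Phi_\nu(p)+4\eps\ell-\frac12\dist(p,p')+2\delta+\frac12$. This gives $\dist(p,p')\leq8\eps\ell+4\delta+1\leq13\eps\ell$.
\end{proof}

\subsection{Common neighbors}
Given $\theta\colon\cA\to\G$, let $\nu=\theta_*\mu$ and $\nu_a=\theta_*P(a,\cdot)$. Think of $\nu$ as the image of the neighbors of the vertex $1$, and of $\nu_a$ as the image of the common neighbors of $1$ and $a$. By Chebyshev's inequality, for $E\subset\G$ and $s>0$,
\begin{equation}\label{eq:cheb}
\mu\{a:|\nu_a(E)-\nu(E)|>s\}\leq\rho^2/s^2.
\end{equation}

\begin{lem}\label{lem:sample}
For all $\eps,\eta\in(0,1)$ there is $\ell_0$ such that the following holds for large $n$. Let $\theta\colon\cA\to\G$ be any map such that $\nu$ gives mass at least $9/10$ to a ball of radius $\ell\geq\ell_0$. Then, for all $a$ outside a set of $\mu$-measure at most $\eta$, every center of $\nu_a$ is within $13\eps\ell$ of every center of $\nu$.
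\end{lem}

\begin{proof}
After translating, we may assume that the ball is $B(1,\ell)$. Put $s=\eps/20$, $\Delta=(j+4)\delta$ and $\ell_0=\Delta/s$. Let $\beta\in(0,s)$ be a constant to be chosen. Define shadows by $\Sh(q,t)=\{y\in\G:(q|y)\geq t\}$.

\smallskip
\noindent\emph{Claim.} Fix $t$. For all $a$ outside a set of measure at most $\bigl((2\beta)^{1/j}+\rho^2/\beta\bigr)/s^2$, and for both ways of writing $\{\nu',\nu''\}=\{\nu,\nu_a\}$,
\begin{equation}\label{eq:shadow}
\nu'(\Sh(q,t))\leq\nu''(\Sh(q,t-\Delta))+s\qquad\text{for all }q\in\G.
\end{equation}

Put $u=t-(j+1)\delta$. Call $q$ \emph{heavy} if $\nu(\Sh(q,u))\geq\beta$, and \emph{light} otherwise. Choose a maximal set of heavy points whose shadows $\Sh(\cdot,u)$ are disjoint. It has at most $1/\beta$ elements. For each heavy $q$ it contains a point $q'$ with $(q|q')\geq u-\delta$, and then \eqref{eq:hyp} gives
\[
\Sh(q,t)\subset\Sh(q',u-2\delta)\subset\Sh(q,t-\Delta).
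\]
Apply \eqref{eq:cheb} to the sets $\Sh(q',u-2\delta)$. This proves \eqref{eq:shadow} for all heavy $q$, outside a set of letters of measure at most $\rho^2/(\beta s^2)$.

If $q$ is light, then $\nu(\Sh(q,t))<s$. It remains to bound the measure of the set $\cA'$ of letters $a$ such that $\nu_a(\Sh(q,t))>s$ for some light $q$. Let $T(c,c')=P^2(c,c')$ if $\theta(c)$ and $\theta(c')$ lie in $\Sh(q,t)$ for a common light point $q$, and let $T(c,c')=0$ otherwise. Then $T$ is a self-adjoint operator on $L^2(\mu)$. Considering two independent neighbors of $a$ in the link, we see that
\[
s^2\mu(\cA')\leq\langle T\one,\one\rangle.
\]
For each $c_0$ with $T(c_0,\cdot)\neq0$, fix a light $q$ with $\theta(c_0)\in\Sh(q,t)$. If $T(c_i,c_{i+1})>0$ for $0\leq i<j$, then $(\theta(c_i)|\theta(c_{i+1}))\geq t-\delta$ for each $i$, so $\theta(c_j)\in\Sh(q,u)$ by \eqref{eq:hyp}. By \eqref{eq:mix}, it follows that $\langle T^j\one,\one\rangle\leq2\beta$. Since $j$ is even, the spectral theorem and Jensen's inequality give $\langle T\one,\one\rangle^j\leq\langle T^j\one,\one\rangle$. Hence $\mu(\cA')\leq(2\beta)^{1/j}/s^2$, and the claim is proved.

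\smallskip
Put $h=s\ell\geq\Delta$, and apply the claim with $t=ih$ for $1\leq i\leq7/s$. Also apply \eqref{eq:cheb} to ensure that $\nu_a(B(1,\ell))\geq7/8$. If $\beta$ is small enough and $n$ is large, the exceptional letters have total measure at most $\eta$. Let $a$ be any other letter and let $|q|\leq7\ell$. The function $t\mapsto\nu'(\Sh(q,t))$ is non-increasing and vanishes for $t>7\ell$. Comparing integrals with sums, we get
\[
\int(q|y)\,d\nu'=\int_0^\infty\nu'(\Sh(q,t))\,dt\leq h+h\sum_{i\geq0}\nu''(\Sh(q,ih))+7h\leq\int(q|y)\,d\nu''+9h.
\]
So $|V_\nu(q)-V_{\nu_a}(q)|\leq18h\leq\eps\ell$, and Lemma \ref{lem:centers} applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:short}]
Take $\eps=1/(52j)$ and $\eta=p_0/4$ in Lemma \ref{lem:sample}, and let $M_0=\lceil\ell_0\rceil$. Every cocycle is $2^iM_0$-short for some $i$. So it suffices to show that an $M$-short cocycle $f$ with $M\geq M_0$ is cohomologous to an $(M/2)$-short cocycle on an invariant set of positive measure.

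Let $g(b)\in L^2(\Omega)$ be the indicator function of $\{\omega:|f(\omega,b)|>M\}$, and let $\Pi$ be the conditional expectation onto the invariant functions. The invariant set where $\Pi\bar g\leq p_0$ has positive measure. We restrict to it. Let $h(\omega)$ be the proportion of triangles $(a,b,c)$ with $|f(\omega a,b)|>M$. Lemma \ref{lem:spectral}, applied to the representation on $L^2(\Omega)$, gives $\|h-\Pi\bar g\|_2\leq3\rho$. So for large $n$ we have $h\leq2p_0$ outside a set of measure $p_0/4$.

Let $\nu^\omega$ and $\nu^\omega_a$ be the measures associated to the map $\theta=f(\omega,\cdot)$. Suppose that $h(\omega)\leq2p_0$. For a triangle we have $\dist(\theta(a),\theta(c))=|f(\omega a,b)|$. So the endpoints of a random walk of length $j$ in the link have images more than $jM$ apart with probability at most $2jp_0=1/50$. By \eqref{eq:mix}, the same probability for two independent letters is at most $1/25$. Hence $\nu^\omega$ gives mass at least $9/10$ to a ball of radius $jM$. By Lemma \ref{lem:sample}, outside a set of pairs $(\omega,a)$ of measure $p_0/2$,
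\begin{equation}\label{eq:close}
\text{every center of $\nu^\omega$ is within $M/4$ of every center of $\nu^\omega_a$.}
\end{equation}

The map $(\omega,a)\mapsto(\omega a,a^{-1})$ preserves $\P\times\mu$. Moreover, \eqref{eq:sym} and the identity $f(\omega,c)=f(\omega,a)f(\omega a,b)$ show that
\[
\nu^\omega_a=f(\omega,a)\cdot\nu^{\omega a}_{a^{-1}}.
\]
Choose a center $\varphi(\omega)$ of $\nu^\omega$ measurably. Outside a set of measure $p_0$, statement \eqref{eq:close} holds for both $(\omega,a)$ and $(\omega a,a^{-1})$. In that case $\varphi(\omega)$ and $f(\omega,a)\varphi(\omega a)$ are both within $M/4$ of any center of $\nu^\omega_a$. Thus the cocycle $\varphi(\omega)^{-1}f(\omega,x)\varphi(\omega x)$ is $(M/2)$-short.
\end{proof}

\section{Geodesics across a link}\label{sec:link}

The following proposition is the main use of the randomness of $R$. The map $\theta$ in the statement may depend on $R$.

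\begin{prop}\label{prop:key}
For all $M\in\mathbb N$ and $\eta>0$ there is $Q$ such that the following holds a.a.s. For every map $\theta\colon\cA\to B(1,M)\subset\G$ there is a set $Z\subset\G$ with $|Z|\leq Q$ such that, for all but a proportion $\eta$ of the triangles $(a,b,c)$, every geodesic from $\theta(a)$ to $\theta(c)$ contains a vertex of $Z\cup Za$.
\end{prop}

Both alternatives occur. Typically the geodesic meets $Z$ when $\theta$ is constant, and it meets $Za$ when $\theta(a)=a$.

Fix $M$ and $\eta$. Put $K=\lceil4MC_0\rceil$, and choose constants
\[
3/2<\alpha<\alpha'<3(1-d).
\]
This is possible because $d<1/2$.

\subsection{Closed sets of generators}
The \emph{support} of a word, or of a set of relators, is the set of generators that occur in it with either sign. Let $R'$ be a sublist of $R$ and let $B\subset S$. A \emph{violator} of $B$ is a set $\cD$ of at most $K$ relators in $R'$, none of them supported in $B$, such that
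\[
|\supp\cD\setminus B|<\alpha|\cD|.
\]
We call $B$ \emph{closed} (for $R'$) if it has no violator. To obtain the \emph{closure} of $B$, we repeatedly adjoin the support of an inclusion-minimal violator until the set is closed. Let $\cE_{R'}(B)$ be the set of relators of $R'$ that are supported in the closure.

\begin{lem}\label{lem:closure}
The closure is the smallest closed set containing $B$. The set $\cE_{R'}(B)$ increases with $B$ and with $R'$. If $R'$ contains every member of $\cE_R(B)$ that is not supported in $B$, then $\cE_{R'}(B)=\cE_R(B)\cap R'$.
\end{lem}

\begin{proof}
Let $C\supset B$ be closed and let $\cD$ be a minimal violator of $B$. Let $\cD'$ consist of the members of $\cD$ that are supported in $C$. Then
\[
|\supp\cD\setminus B|\geq\alpha|\cD\setminus\cD'|+|\supp\cD'\setminus B|.
\]
So $\cD'$ is also a violator, and $\cD=\cD'$. Hence the process never leaves $C$, which proves the first assertion. The second follows, since a set that is closed for a list is closed for every sublist. In the situation of the third, the process for $R$ is also a valid process for $R'$.
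\end{proof}

Call $T\subset S$ \emph{$L$-generic} if $|\supp\cD\setminus T|\geq\alpha'|\cD|$ for every set $\cD$ of at most $L$ relators of $R$.

\begin{lem}\label{lem:generic}
Fix integers $k$ and $L$.
\begin{enumerate}
\item A.a.s., the empty set is $L$-generic, and the support of $k$ independent uniform letters is $L$-generic with probability $1-o(1)$.
\item If $T$ is $L$-generic and $L>K+|B|/(\alpha'-\alpha)$, then $|\cE_R(B\cup T)|\leq|B|/(\alpha'-\alpha)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix $T$ with $|T|\leq k$. The expected number of sets of $t$ relators whose support has exactly $v$ generators outside $T$ is $O(n^v|R|^tn^{-3t})=O(n^{v-3(1-d)t})$. This tends to zero when $1\leq t\leq L$ and $v<\alpha't$. Now apply Markov's inequality.

(2) Put $\lambda=|B|/(\alpha'-\alpha)$. At some stage of the closure process, let $C$ be the current set and let $\cD$ be the union of the violators used so far. These violators are disjoint, so $|C\setminus T|\leq|B|+\alpha|\cD|$. Let $\cD'\supset\cD$ be any set of at most $L$ relators supported in $C$. Then $\alpha'|\cD'|\leq|B|+\alpha|\cD'|$, so $|\cD'|\leq\lambda$. Each step adds at most $K$ relators to $\cD$, so by induction $|\cD|\leq\lambda$ at every stage. If more than $\lambda$ relators were supported in the final set, we could choose $\cD'$ with $\lfloor\lambda\rfloor+1$ elements, a contradiction.
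\end{proof}

\subsection{Good triples}
We now regard $\theta$ as a map from $\cA$ to words of length at most $M$. For any triple $(a,b,c)\in\cA^3$, let $B(a,b,c)$ be the union of the supports of $\theta(a)$, $\theta(c)$, $a$, $b$ and $c$. By Lemma \ref{lem:generic}, a.a.s.
\[
|\cE_R(B(a,b,c))|\leq K_1:=\lceil(2M+3)/(\alpha'-\alpha)\rceil
\]
for all $\theta$ and all triples. Put $\zeta=\eta/(20(2K_1+1))$.

A \emph{datum} of size $K_2$ consists of a map $\theta$ as above, a set $A_0\subset S$, and sets $A(a)\subset S$ for $a\in\cA$. We require that $A(a)$ contains the supports of $a$ and $\theta(a)$, and that all these sets have at most $K_2$ elements. A triple $(a,b,c)\in\cA^3$ is \emph{good} for the datum and a sublist $R'$ if:
\begin{enumerate}
\item[(G1)] every relator in $\cE_{R'}(B(a,b,c))$ is supported in $A(a)$ or in $A(c)$;
\item[(G2)] $A(a)\cap A(c)\subset A_0$;
\item[(G3)] the generator underlying $b$ is not in $A(a)\cup A(c)$.
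\end{enumerate}
Otherwise it is \emph{bad}. A triple that is bad for $R'$ is bad for every larger list. We first treat triples of independent letters.

\begin{lem}\label{lem:independent}
There is $K_2$ such that, a.a.s., every $\theta$ extends to a datum of size $K_2$ for which at most a proportion $\zeta$ of all triples in $\cA^3$ are bad for $R$.
\end{lem}

\begin{proof}
Let $k$ be a large constant, chosen below, and let $\tau=1/(2k^2)$. Let $a,b,c$ be independent uniform letters, and write $\cE(a,b,c)=\cE_R(B(a,b,c))$. This set is symmetric in $a$ and $c$. Let $\cR(a)$ be the set of relators that belong to $\cE(a,b,c)$ with probability at least $\tau$, either unconditionally or conditionally on the value of $a$. Then $|\cR(a)|\leq2K_1/\tau$. Put
\[
A(a)=\supp a\,\cup\,\supp\theta(a)\,\cup\,\supp\cR(a),
\]
so that $|A(a)|\leq K':=M+1+6K_1/\tau$.

Let $q$ be the probability that $\cE(a,b,c)$ contains a relator outside $\cR(a)\cup\cR(c)$. This bounds the probability that (G1) fails. Choose independent uniform letters $a_i$, $c_l$ and $b_{il}$ for $1\leq i,l\leq k$, and put $\cE_{il}=\cE(a_i,b_{il},c_l)$. Condition on $(a_i,b_{il},c_l)$. A given relator outside $\cR(a_i)\cup\cR(c_l)$ then belongs to each other set $\cE_{i'l'}$ with probability less than $\tau$. So with probability at least $1/2$ it belongs to none of them. Therefore
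\[
\E\,\Bigl|\bigcup_{i,l}\cE_{il}\Bigr|\geq k^2q/2.
\]

On the other hand, let $T$ be the support of the letters $b_{il}$. Let $B$ be the union of the supports of the $a_i$, $c_l$, $\theta(a_i)$ and $\theta(c_l)$, so that $|B|\leq2k(M+1)$. Every $\cE_{il}$ is contained in $\cE_R(B\cup T)$. By Lemma \ref{lem:generic}, with probability $1-o(1)$ this set has at most $2k(M+1)/(\alpha'-\alpha)$ elements. The error term does not depend on $\theta$, and the union always has at most $k^2K_1$ elements. Hence
\[
q\leq\frac{4(M+1)}{(\alpha'-\alpha)k}+o(1).
\]
We choose $k$ so that $q\leq\zeta/2$ for large $n$.

Let $A_0$ be the set of generators that belong to $A(a)$ with probability at least $\zeta/(4K')$. Then $|A_0|\leq4K'^2/\zeta$, and (G2) fails with probability at most $\zeta/4$. Finally, (G3) fails with probability at most $2K'/n$.
\end{proof}

Next we pass from independent letters to actual triangles. This is where we use $d>1/3$ to take a union bound over all data.

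\begin{lem}\label{lem:decouple}
A.a.s., every $\theta$ extends to a datum of size $K_2$ such that all but a proportion $\eta$ of the triangles $(a,b,c)\in R^*$ are good for $R\setminus\{r\}$, where $r$ is the relator from which the triangle comes.
\end{lem}

\begin{proof}
It suffices to treat each of the six ways of reading a relator as a triple separately. Fix one, and write $t_i$ for the triple read from $r_i$. The triples $t_i$ are independent, and the law of each is at most twice the uniform law on $\cA^3$. Put $m=\lceil2e^2\zeta|R|\rceil$. For a set $I$ of indices, let $R_I=(r_i)_{i\notin I}$.

We claim that a.a.s.\ there is no pair consisting of a datum of size $K_2$ and a set $I$ of $m$ indices such that:
\begin{enumerate}
\item[(i)] at most a proportion $\zeta$ of all triples are bad for $R_I$;
\item[(ii)] $t_i$ is bad for $R_I$ for every $i\in I$.
\end{enumerate}
The set of data is defined without reference to $R$ and has $e^{O(n\log n)}$ elements. Fix a datum and $I$, and condition on $R_I$. If (i) holds, then (ii) has probability at most $(2\zeta)^m$. So the probability that such a pair exists is at most
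\[
e^{O(n\log n)}\binom{|R|}{m}(2\zeta)^m\leq e^{O(n\log n)}e^{-m}.
\]
This tends to zero because $m$ has order $n^{3d}$ and $3d>1$.

Given $\theta$, take the datum from Lemma \ref{lem:independent}. It satisfies (i) for every $I$. Let $J$ be the set of indices $i$ such that $t_i$ is bad for $R\setminus\{r_i\}$, and let $W_i=\cE_R(B(t_i))\setminus\{r_i\}$. The relator $r_i$ is supported in $B(t_i)$. So by Lemma \ref{lem:closure}, if $i\in J$, then $t_i$ is bad for every sublist that contains $W_i$.

Join $i,i'\in J$ by an edge if $r_{i'}\in W_i$ or $r_i\in W_{i'}$. This graph has at most $K_1|J|$ edges, so it has an independent set of size at least $|J|/(2K_1+1)$. An independent set $I$ of size $m$ would satisfy (ii), contrary to the claim. Thus $|J|<(2K_1+1)m\leq\eta|R|$ for large $n$.
\end{proof}

\subsection{Fillings}
We can now prove the proposition. Chains and cochains in $X$ have coefficients in $\mathbb Z/2$.

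\begin{proof}[Proof of Proposition \ref{prop:key}]
Represent each $\theta(a)$ by a word of length at most $M$, which we also view as a path starting at $1$. Take the datum given by Lemma \ref{lem:decouple}. Let $Z$ be the set of elements of $\G$ represented by words of length at most $3K+2M$ that are supported in $A_0$. Its size is bounded by a constant $Q$.

Let $(a,b,c)$ be a triangle that comes from the relator $r$ and is good for $R\setminus\{r\}$. Let $v$ be a geodesic from $\theta(a)$ to $\theta(c)$. We show that $v$ meets $Z\cup Za$. The three paths form a loop of length at most $4M$. By Theorem \ref{thm:hyp}, there is a $2$-chain $F$ with at most $K$ cells such that
\[
\partial F=\theta(a)+v+\theta(c).
\]

\smallskip
\noindent\emph{Step 1: every cell of $F$ is labeled by $r$, or by a relator supported in $A(a)$ or in $A(c)$.}

Let $C$ be the closure of $B(a,b,c)$ for $R$. Call an edge \emph{outer} if its generator is not in $C$, and \emph{inner} otherwise. Let $F_1$ consist of the cells of $F$ that have an outer edge, and let $k$ be the number of these cells. By (G1) and Lemma \ref{lem:closure}, it is enough to show that $k=0$.

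For $i\geq1$, let $\cD_i$ be the set of relators that label at least $i$ cells of $F_1$. Two distinct cells with the same label have distinct edges in any given position. So each generator in $\supp\cD_i$ labels at least $i$ distinct edges in cells of $F_1$. Since $C$ is closed, the number of outer edges in cells of $F_1$ is at least
\[
\sum_{i\geq1}|\supp\cD_i\setminus C|\geq\alpha\sum_{i\geq1}|\cD_i|=\alpha k.
\]

The paths $\theta(a)$ and $\theta(c)$ have no outer edges. So the outer edges of $v$ are exactly the outer edges of $\partial F_1$. Let $k_1$ be their number, and let $k_2$ be the number of other outer edges in cells of $F_1$. Each of the latter occurs at least twice as a side of a cell of $F_1$. Let $k_3$ be the number of sides of cells of $F_1$ that are inner edges, counted with multiplicity. Then
\[
k_1+k_2\geq\alpha k\qquad\text{and}\qquad k_1+2k_2+k_3\leq3k.
\]
The chain $v+\partial F_1$ has the same boundary as $v$, and it has at most $|v|-k_1+k_3$ edges. As $v$ is a geodesic, $k_3\geq k_1$. Hence $2\alpha k\leq3k$. Since $\alpha>3/2$, we conclude that $k=0$.

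\smallskip
\noindent\emph{Step 2: $v$ meets $Z\cup Za$.}

Let $Y$ be the graph formed by the paths $\theta(a)$ and $\theta(c)$ and the boundaries of the cells of $F$. It contains $v$ and has at most $3K+2M$ edges. Let $H$ be the set of vertices joined to $1$ by a path in $Y$ whose label is supported in $A_0$. Then $1\in H\subset Z$. We define a $1$-cochain $\xi$ on $Y$ according to the generator labeling each edge.
\begin{itemize}
\item If the generator lies in $A(a)$, then $\xi=0$.
\item If the generator lies in $A(c)$, then $\xi$ is the number of endpoints of the edge in $H$, modulo $2$.
\item Otherwise, by Step 1, the edge is the side labeled $b$ of a cell labeled $r$. This cell has vertices $g$, $ga$, $gc$, and the edge joins $ga$ to $gc$. We put $\xi=\one_H(g)+\one_H(gc)$.
\end{itemize}
The first two rules agree on $A(a)\cap A(c)$ by (G2), since an edge of $Y$ with generator in $A_0$ has both or neither of its endpoints in $H$. By (G3), the side labeled $b$ of every cell labeled $r$ falls under the third rule, and it determines $g$.

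The cochain $\xi$ vanishes on the boundary of every cell of $F$. This is clear for relators supported in $A(a)$ or in $A(c)$. For a cell labeled $r$, the side labeled $a$ contributes $0$ and the other two sides contribute equal amounts. Therefore
\[
\xi(v)=\xi(\theta(a))+\xi(\theta(c))=1+\one_H(\theta(c)).
\]
If $v$ has a vertex in $H$, we are done. Otherwise $\xi(v)=1$, and some edge of $v$ has $\xi=1$. Its endpoints are not in $H$, so it falls under the third rule, with $g\in H$. Then $ga$ is a vertex of $v$ that lies in $Za$.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

In this section we assume that $n$ is large and that $\G$ satisfies the conclusions of Theorem \ref{thm:hyp}, Lemma \ref{lem:link} and Proposition \ref{prop:short}, and of Proposition \ref{prop:key} with $M=M_0$ and $\eta=1/4$. These conditions involve only the presentation, and they hold a.a.s.

\subsection{Cocycles}

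\begin{thm}\label{thm:cocycle}
For every cocycle $f\colon\Omega\times\G\to\G$ there is an invariant partition $\Omega=\Omega_0\sqcup\Omega_1$ such that $f$ is cohomologous to $\chi_e$ on $\Omega_e$ for $e=0,1$.
\end{thm}

\begin{proof}
By exhaustion, it suffices to find an invariant set of positive measure on which $f$ is cohomologous to $\chi_0$ or to $\chi_1$. By Proposition \ref{prop:short}, we may assume that $f$ is $M_0$-short. By Lemma \ref{lem:invariant}, it suffices to show that $\pi_0$ or $\pi_1$ has a nonzero invariant vector. Suppose that neither does.

Define $\theta_\omega(a)=f(\omega,a)$ if $|f(\omega,a)|\leq M_0$, and $\theta_\omega(a)=1$ otherwise. Let $Z(\omega)$ be the set that Proposition \ref{prop:key} associates to $\theta_\omega$. If $|f(\omega,b)|\leq M_0$, let $Y(\omega,b)$ be the vertex set of a geodesic from $1$ to $f(\omega,b)$. Otherwise let $Y(\omega,b)$ be empty. Only finitely many choices are involved, so these sets can be chosen measurably.

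Choose $\omega$ and a triangle $(a,b,c)$ at random. With probability at least $1-3p_0$, the elements $f(\omega,a)$, $f(\omega,c)$ and $f(\omega a,b)$ all have length at most $M_0$. In that case $f(\omega,a)Y(\omega a,b)$ is the vertex set of a geodesic from $\theta_\omega(a)$ to $\theta_\omega(c)$. So with probability at least $1-3p_0-1/4\geq1/2$, this set meets $Z(\omega)\cup Z(\omega)a$.

Let $g(b)=\one_{Y(\cdot,b)}$ and $F=\one_{Z(\cdot)}$, regarded as vectors in $L^2(\Omega;\ell^2\G)$. They satisfy $\|g(b)\|^2\leq M_0+1$ and $\|F\|^2\leq Q$. We have shown that
\[
\frac12\leq\sum_{e=0}^1\E\,\bigl|f(\omega,a)Y(\omega a,b)\chi_e(a)^{-1}\cap Z(\omega)\bigr|
=\sum_{e=0}^1\bigl\langle\E\,\pi_e(a)g(b),F\bigr\rangle.
\]
By Lemma \ref{lem:spectral}, the right side is at most $6\rho\sqrt{(M_0+1)Q}$. The constants $M_0$ and $Q$ do not depend on $n$, and $\rho\leq n^{-\kappa}$. This is a contradiction for large $n$.
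\end{proof}

\begin{cor}\label{cor:virtual}
Every homomorphism $\psi$ from a finite-index subgroup $\G_0\leq\G$ to $\G$ is trivial or is the restriction of an inner automorphism of $\G$.
\end{cor}

\begin{proof}
Let $\Omega=\G_0\backslash\G$, and choose coset representatives $s(\omega)$ with $s(\G_0)=1$. Then $f(\omega,x)=\psi\bigl(s(\omega)\,x\,s(\omega x)^{-1}\bigr)$ is a cocycle. The action is transitive, so $f$ is cohomologous to $\chi_0$ or to $\chi_1$. Evaluate at $\omega=\G_0$ and $x\in\G_0$.
\end{proof}

\subsection{Measure equivalence}

\begin{thm}\label{thm:ME}
Every self-coupling of $\G$ is taut. Every countable group measure equivalent to $\G$ admits a homomorphism to $\G$ with finite kernel and finite-index image.
\end{thm}

\begin{proof}
Let $\Sigma$ be a self-coupling, and let $\Omega$ be a fundamental domain for the left action. Identify $\Sigma$ with $\G\times\Omega$. The right action then takes the form
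\[
(\gamma,\omega)x=(\gamma f(\omega,x),\omega x)
\]
for a measure-preserving action on $\Omega$ and a cocycle $f$. By Theorem \ref{thm:cocycle}, there is $\varphi\colon\Omega\to\G$ such that $f(\omega,x)=\varphi(\omega)\chi_e(x)\varphi(\omega x)^{-1}$ on $\Omega_e$.

The set $\{(\varphi(\omega)^{-1},\omega):\omega\in\Omega_0\}$ has finite measure and is invariant under the right action. That action has a fundamental domain and $\G$ is infinite, so the set is null. Thus $\Omega=\Omega_1$, and the map $\Psi(\gamma,\omega)=\gamma\varphi(\omega)$ is equivariant for both actions. The second assertion follows from Theorem \ref{thm:BFS}.
\end{proof}

\subsection{Lattice envelopes}

\begin{thm}\label{thm:envelopes}
If $G$ is a locally compact group containing $\G$ as a lattice, then $G=K\rtimes\G$ for a compact open normal subgroup $K$. The group $\G$ is graphically discrete and action rigid.
\end{thm}

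\begin{proof}
An open $\sigma$-compact subgroup of $G$ containing $\G$ has finite index, so $G$ is $\sigma$-compact. By the Kakutani--Kodaira theorem, $G$ has a compact normal subgroup with second countable quotient. As $\G$ is torsion-free, it embeds as a lattice in this quotient. Theorems \ref{thm:ME} and \ref{thm:BFS} now give a continuous homomorphism $\psi\colon G\to\G$ with compact open kernel $K$. The intersection $K\cap\G$ is finite, hence trivial. By Corollary \ref{cor:virtual}, $\psi|_\G$ is an automorphism. Therefore $G=K\rtimes\G$.

Suppose that $\G$ acts geometrically on a proper metric space $X'$. The action is faithful since $\G$ is torsion-free, so $\G$ is a uniform lattice in $\Isom(X')$. Thus $\Isom(X')=K\rtimes\G$ is compact-by-discrete. Any other group acting geometrically on $X'$ maps to $\Isom(X')/K\cong\G$ with finite kernel and finite-index image. The same argument applies to the automorphism group of a connected locally finite graph.
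\end{proof}

\begin{thebibliography}{MSSW}

\bibitem[A\L\'S15]{ALS15} S.~Antoniuk, T.~\L uczak and J.~\'Swi\k{a}tkowski, \emph{Random triangular groups at density $1/3$}, Compos. Math. \textbf{151} (2015), 167--178.

\bibitem[BFS13]{BFS13} U.~Bader, A.~Furman and R.~Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. \textbf{194} (2013), 313--379.

\bibitem[BFS20]{BFS20} U.~Bader, A.~Furman and R.~Sauer, \emph{Lattice envelopes}, Duke Math. J. \textbf{169} (2020), 213--278.

\bibitem[Fur99]{Fur99} A.~Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. (2) \textbf{150} (1999), 1059--1081.

\bibitem[Fur11]{Fur11} A.~Furman, \emph{A survey of measured group theory}, in Geometry, rigidity, and group actions, Univ. Chicago Press, 2011, 296--374.

\bibitem[Gab02]{Gab02} D.~Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{95} (2002), 93--150.

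\bibitem[GH21]{GH21} V.~Guirardel and C.~Horbez, \emph{Measure equivalence rigidity of $\Out(F_N)$}, arXiv:2103.03696.

\bibitem[Gro03]{Gro03} M.~Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003), 73--146.

\bibitem[HH25]{HH25} C.~Horbez and J.~Huang, \emph{Measure equivalence rigidity among the Higman groups}, J. Eur. Math. Soc. (2025).

\bibitem[Hru93]{Hru93} E.~Hrushovski, \emph{A new strongly minimal set}, Ann. Pure Appl. Logic \textbf{62} (1993), 147--166.

\bibitem[Hu26]{Hu26} X.-Y.~Hu, \emph{Graphical discreteness, Coxeter doublings and generalized polygons}, arXiv:2609.28550.

\bibitem[IN05]{IN05} H.~Izeki and S.~Nayatani, \emph{Combinatorial harmonic maps and discrete-group actions on Hadamard spaces}, Geom. Dedicata \textbf{114} (2005), 147--188.

\bibitem[Kap26]{Kap26} I.~Kapovich, \emph{Small cancellation stability and isomorphism rigidity for generic finitely presented groups}, arXiv:2608.17238.

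\bibitem[Kid10]{Kid10} Y.~Kida, \emph{Measure equivalence rigidity of the mapping class group}, Ann. of Math. (2) \textbf{171} (2010), 1851--1901.

\bibitem[KK13]{KK13} M.~Kotowski and M.~Kotowski, \emph{Random groups and property (T): \.Zuk's theorem revisited}, J. Lond. Math. Soc. (2) \textbf{88} (2013), 396--416.

\bibitem[MS06]{MS06} N.~Monod and Y.~Shalom, \emph{Orbit equivalence rigidity and bounded cohomology}, Ann. of Math. (2) \textbf{164} (2006), 825--878.

\bibitem[MSSW]{MSSW} A.~Margolis, S.~Shepherd, E.~Stark and D.~Woodhouse, \emph{Graphically discrete groups and rigidity}, arXiv:2303.04843.

\bibitem[OAI26]{OAI26} OpenAI, \emph{The Hilbert--Smith conjecture in every finite dimension}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[Oll04]{Oll04} Y.~Ollivier, \emph{Sharp phase transition theorems for hyperbolicity of random groups}, Geom. Funct. Anal. \textbf{14} (2004), 595--679.

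\bibitem[Oll05]{Oll05} Y.~Ollivier, \emph{A January 2005 invitation to random groups}, Ensaios Mat. \textbf{10}, Soc. Brasil. Mat., 2005.

\bibitem[Pop07]{Pop07} S.~Popa, \emph{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups}, Invent. Math. \textbf{170} (2007), 243--295.

\bibitem[SS88]{SS88} S.~Shelah and J.~Spencer, \emph{Zero-one laws for sparse random graphs}, J. Amer. Math. Soc. \textbf{1} (1988), 97--115.

\bibitem[Tro12]{Tro12} J.~A.~Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math. \textbf{12} (2012), 389--434.

\bibitem[\.Zuk03]{Zuk03} A.~\.Zuk, \emph{Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. \textbf{13} (2003), 643--670.

\end{thebibliography}

\end{document}
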